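\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbf E}
\newcommand{\LL}{\mathcal L}
\newcommand{\NN}{\mathcal N}
\newcommand{\FF}{\mathcal F}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Var}{\operatorname{Var}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\begin{document}

\begin{center}
{\Large\bf Boltzmann Equation for a Dilute Gas of\\[1mm]
Aharonov-Bohm Solenoids and Other Strong Scatterers}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
A quantum particle moving among randomly placed scatterers is shown to obey, in the low density limit and for all macroscopic times, the linear Boltzmann equation with the exact cross-section. The result holds in every dimension $d\ge2$ and for compactly supported scatterers of any strength. It covers hard obstacles, point interactions, and thin solenoids with a return flux and an arbitrary $\delta$--type interaction. For long solenoids the equation is computed explicitly. Besides the Aharonov-Bohm cross-section it contains a transverse force proportional to the sine of the flux.
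\end{abstract}

\section{Introduction}

Our goal is to derive from the Schr\"odinger equation the transport equation for a particle in a dilute random gas of thin solenoids, each carrying a magnetic flux and a singular potential barrier.

The formal expression for the Hamiltonian in the plane is
\be\label{formal}
\Big(-i\nabla+\sum_{x\in X}A_\ell(y-x)\Big)^2+{\rm const}\sum_{x\in X}\delta(y-x),
\qquad A_\ell=\alpha\,\kappa(r/\ell)\,\nabla\theta .
\ee
Here $X$ is a Poisson process of density $\rho$, $r$ and $\theta$ are polar coordinates, and $0<\alpha<1$. The smooth function $\kappa$ equals 1 on $[0,1/2]$ and 0 on $[1,\infty[$. Thus the flux $2\pi\alpha$ returns at a distance of order $\ell$, which plays the role of the length of the solenoid. We let $\rho\to0$ on space and time scales of order $1/\rho$, and afterwards $\ell\to\infty$.

For one infinitely long solenoid, D\k abrowski and \v S\v tov\'{\i}\v cek \cite{DS} and Adami and Teta \cite{AT} showed that the barrier stands for a boundary condition labelled by $U(2)$, and they computed the scattering matrix. The paper \cite{DS} ends by asking for the physical consequences of the cross-section. The usual way from a cross-section to transport coefficients is the linear Boltzmann equation, which has been derived from quantum mechanics in two cases.

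The first is the weak coupling limit, where only the Born approximation survives. It was treated by Spohn \cite{Sp} for short times and by Erd\H os and Yau \cite{EY} for all times. For the lattice model, Black, Drogin and Hern\'andez \cite{BDH} replaced the graph expansions by self-consistent equations, concentration of measure and bounds of Tomas-Stein type.

The second is the low density limit for a smooth potential which is so small that its Born series converges. It is due to Eng and Erd\H os \cite{EE} for $d=3$; see Mikkelsen \cite{Mi} for $d\ge3$, and \cite{Ca}, \cite{Gr} for models with a phenomenological damping. A solenoid, a point interaction or a hard obstacle admits no such expansion. To our knowledge the low density limit has not been established for any of these, nor for any scatterer in the plane.

We prove it for general compactly supported scatterers in all dimensions $d\ge2$. The main step is to make the scatterers slightly absorbing. By stationarity this changes the dynamics very little. On the other hand, the absorption controls the total force exerted on a wave. The multiplier method of Morawetz, in the form of Perthame and Vega \cite{PV}, then gives resolvent bounds valid for \emph{every} configuration. With them we justify the equations of Foldy \cite{Fo} by a concentration argument, an idea which we take from \cite{BDH}.

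For long solenoids the limit contains a force which is invisible in the cross-section. It is the transverse force of Iordanskii \cite{Io}, known from one-centre calculations \cite{So}, \cite{Sh}, \cite{Be}, \cite{KR}.

\section{Hamilton operators of the gas}

Let $d\ge2$, $P=-i\nabla$, $e_p(y)=e^{ip\cdot y}$, $\langle y\rangle=(1+y^2)^{1/2}$ and $L_\pm=L^2(\R^d,\langle y\rangle^{\pm2}dy)$. Scalar products are antilinear in the first argument. We call a self-adjoint operator in $L^2(\R^d)$ \emph{free} in an open set $\Omega$ if it extends $-\Delta$ on $C_0^\infty(\Omega)$. Interior elliptic estimates then apply in $\Omega$ to the elements of its domain.

A \emph{scatterer} is a self-adjoint operator $h$ which is free outside a ball, and whose resolvent multiplied by the indicator of any ball lies in some Schatten class. We choose the unit of length so that $h$ is free for $|y|>1$. Examples are compactly supported bounded potentials of any size and sign, point interactions for $d=2,3$, and Dirichlet obstacles (with the decoupled interior added). Another example is $(-i\nabla+A_\ell)^2$ with any of the boundary conditions of \cite{DS}. There the Schatten property follows from the diamagnetic inequality and from Krein's formula, which has rank two.

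We recall some standard facts (\cite{Ag}, \cite{SZ}, \cite{Ch}, \cite[Ch.~4]{DZ}). Outside a discrete set of energies $E=k^2>0$, the resolvent of $h$ extends from $\Im z>0$ to the real axis, continuously in the norm of operators $L_+\to L_-$. We call such energies regular, and write $G_0=(P^2-E-i0)^{-1}$. The scattering solution with incident wave $e_p$, $p^2=E$, equals $e_p-G_0q_p$ outside a ball, with $q_p$ compactly supported. The amplitude $\tau(p',p)=\langle e_{p'},q_p\rangle$ is smooth on the sphere $|p|=|p'|=k$, and
$$
S(k)=1-i\pi(2\pi)^{-d}k^{d-2}\,\tau
$$
is unitary in $L^2(S^{d-1})$. The collision operator is
\be\label{coll}
(\LL\beta)(p)=(2\pi)^{1-d}\int\delta(p'^2-p^2)\,|\tau(p',p)|^2\big(\beta(p')-\beta(p)\big)\,dp' .
\ee
Its jump rate is the speed $2k$ times the differential cross-section. By unitarity the total rate equals $-2\Im\tau(p,p)$. The \emph{random flight} $(x_t,p_t)$ is the Markov process with generator $2p\cdot\nabla_x+\LL$. Its law solves the linear Boltzmann equation.

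Let $X$ be a Poisson process of density $\rho$. A point of $X$ is \emph{isolated} if all other points are at a distance greater than 20, and $\tilde X$ is the set of isolated points. A subscript $x$ on an operator denotes its translate to $x$. The Hamiltonian of the gas is any self-adjoint operator $H=H_X$, measurable and translation covariant in $X$, such that

\smallskip
\noindent(i) $H$ is free in $\{\dist(y,X)>1\}$;

\noindent(ii) for $x\in\tilde X$, $H$ extends the restriction of $h_x$ to functions supported in $|y-x|<10$.
\smallskip

\noindent Nothing is assumed about overlapping scatterers, and $H$ need not be semibounded.

Such operators exist. For small $\rho$ the balls of radius 10 around the points form finite clusters, and one may choose a self-adjoint realization for each cluster. The glued operator is essentially self-adjoint on compactly supported functions (cf.\ \cite{KMN}). Indeed, there are cutoffs tending to 1, with uniformly bounded derivatives, which are locally constant on $\{\dist(y,X)<5\}$. By elliptic estimates they approximate every element of the domain of the adjoint in the graph norm. This gives a meaning to (\ref{formal}).

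We test the state with the observables
$$
B=e^{i\rho\xi\cdot y}\beta(P),\qquad \xi\in\R^d,\quad\beta\in C_0^\infty(\R^d),
$$
and set $B(t)=e^{itH/\rho}Be^{-itH/\rho}$. Stationarity implies that
$$
\EE\,B(t)=e^{i\rho\xi\cdot y}F_\rho(t,P),\qquad |F_\rho|\le\|\beta\|_\infty .
$$
Let $F$ be the solution of
\be\label{boltz}
\partial_tF=(2i\xi\cdot p+\LL)F,\qquad F(0,p)=\beta(p).
\ee

\medskip\noindent{\bf Theorem 1.} {\it For every scatterer, every $t\ge0$ and all $\xi,\beta$, the following holds as $\rho\to0$.

\noindent{\rm(a)} $F_\rho(t,\cdot)\to F(t,\cdot)$ in $L^2_{\rm loc}(\R^d)$.

\noindent{\rm(b)} Let $\psi_\rho$ be unit vectors with uniformly integrable momentum densities $|\hat\psi_\rho|^2$. Suppose that $\langle\psi_\rho,B\psi_\rho\rangle\to\int e^{i\xi\cdot x}\beta(p)\,d\mu_0$ for all $\xi,\beta$, with a probability measure $\mu_0$. Then
$$
\EE\langle\psi_\rho,B(t)\psi_\rho\rangle\to\int e^{i\xi\cdot x}\beta(p)\,d\mu_t ,
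$$
where $\mu_t$ is the law at time $t$ of the random flight started from $\mu_0$.

\noindent{\rm(c)} For every fixed $\psi\in L^2(\R^d)$, $\langle\psi,B(t)\psi\rangle\to\int F(t,p)|\hat\psi(p)|^2dp$ in probability.}
\medskip

Part (b) follows from (a). The densities $|\hat\psi_\rho|^2$ are tight and uniformly integrable, and $|\langle\psi,e^{i\rho\xi\cdot y}f(P)\psi\rangle|\le\|f\hat\psi\|$ for unit vectors. Hence $F_\rho$ can be replaced by $F$, and $F$ by a test function, with an arbitrarily small error. Parts (a) and (c) are proved in the next three sections.

\section{Absorbing scatterers and their resolvents}

For $Y\subset\R^d$, let $\chi_Y$ be the indicator of $\{\dist(y,Y)>9/2\}$ convolved with a fixed mollifier of radius $1/2$. It vanishes at distance $\le4$ from $Y$ and equals 1 at distance $\ge5$. We abbreviate $\chi=\chi_{\tilde X}$. Let $\tilde H$ be the glued operator which has scatterers only at the points of $\tilde X$. For $0<\gamma\le1$ and $z=E+i\eta$, $\eta>0$, we define
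$$
w(y)=e^{-\dist(y,X)},\qquad K=\tilde H-i\gamma w^2,\qquad G=(K-z)^{-1}.
$$
Note that $|\nabla w|\le w$ and $\EE\,w(y)^2\le C\rho$. If $u=Gg$ then
\be\label{energy}
\eta\|u\|^2+\gamma\|wu\|^2=\Im\langle g,u\rangle .
\ee

Let us first compare $K$ with $H$. We call a random operator $A$ covariant if a translation of $X$ translates $A$, up to a phase factor. With $Q$ the unit cube, put
$$
\tn A^2=\EE\|A1_Q\|_{HS}^2=\EE\|1_QA\|^2_{HS}.
$$
The two expressions agree by stationarity. This norm does not increase when $A$ is multiplied, from either side, by a covariant contraction. Moreover,
\be\label{tau}
\begin{gathered}
\tn{\EE A}\le\tn A,\qquad \tn{e^{i\rho\xi\cdot y}f(P)}=(2\pi)^{-d/2}\|f\|,\\
\EE\|A\psi\|^2\le(2\pi)^d\|\hat\psi\|_\infty^2\tn A^2 .
\end{gathered}
\ee
The last relation holds because $\EE A^*A$ is a function of $P$. Let $\Pi$ be the spectral projection of $P$ onto a ball. We claim that, for every $t$,
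\be\label{compare}
\lim_{\gamma\to0}\ \limsup_{\rho\to0}\ \sup_{0\le s\le t/\rho}\tn{\Pi(e^{-isH}-e^{-isK})\Pi}=0 .
\ee

Let $\Theta$ be the spectral projection of $H$ onto $[-\Lambda,\Lambda]$. Elliptic estimates give $|u(y)|+|\nabla u(y)|\le C_\Lambda\|u\|$ if $u=\Theta u$ and $\dist(y,X)\ge2$. Next let $x\in\tilde X$, and let $\varphi$ be a cutoff supported in $|y-x|<10$ and equal to 1 for $|y-x|\le2$. For $u$ in the domain of $H$, the norm $\|(h_x+i)\varphi u\|$ is bounded by the norms of $u$ and $Hu$ on a slightly larger ball. We iterate this on finitely many nested balls and use H\"older's inequality for Schatten classes. The result is $\|1_{|y-x|\le2}\Theta\|_{HS}\le C_\Lambda$.

Set $\chi_c=\chi_{X\setminus\tilde X}$. Since $X\setminus\tilde X$ has density $O(\rho^2)$, the two bounds yield
$$
\tn{w\chi_c\Theta}^2\le C_\Lambda\rho,\qquad \tn{w^{-1}[-\Delta,\chi_c]\Theta}^2\le C_\Lambda\rho^2 .
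$$
The vector $e(s)=(\chi_ce^{-isH}-e^{-isK}\chi_c)\Theta\psi$ satisfies $i\dot e=Ke+Z$, where
$$
Z=\big(i\gamma w^2\chi_c-[-\Delta,\chi_c]\big)\Theta e^{-isH}\psi .
$$
Hence $\frac d{ds}\|e\|^2\le-2\gamma\|we\|^2+2\|we\|\|w^{-1}Z\|\le\|w^{-1}Z\|^2/2\gamma$. Summing over a basis of $L^2(Q)$ we get
$$
\tn{(\chi_ce^{-isH}-e^{-isK}\chi_c)\Theta}^2\le C_\Lambda\, s\,(\gamma\rho+\rho^2/\gamma).
$$
Finally, $\tn{(1-\chi_c)\Pi}\le C\rho$ and
$$
\tn{(1-\Theta)\Pi}\le\tn{(1-\chi_X)\Pi}+\Lambda^{-1}\tn{\Delta\chi_X\Pi}\le C(\rho^{1/2}+\Lambda^{-1}).
$$
Letting $\rho\to0$, $\gamma\to0$ and $\Lambda\to\infty$, in this order, proves (\ref{compare}).

The rest of this section is deterministic. Let $E$ stay in a compact subset of $]0,\infty[$ and let $\eta\le1$. Constants may depend on this subset and on $\gamma$, but not on $X$ or $\eta$. Write $\|u\|_{x,R}$ for the $L^2$ norm on the ball $|y-x|<R$, and set
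\begin{align*}
[g]&=\inf\big\{\|\langle y-x_0\rangle g_1\|+\eta^{-1/2}\|g_2\|:\ g=g_1+g_2,\ x_0\in\R^d\big\},\\
\NN(u)^2&=\eta\|u\|^2+\|wu\|^2+\sup_{x,\,R\ge1}R^{-1}\|u\|_{x,R}^2 .
\end{align*}
Then $\|g\|\le[g]$ and $\|\langle y-x_0\rangle^{-1}u\|\le C\NN(u)$. Our basic estimate is
\be\label{mor}
\NN(Gg)\le C[g].
\ee

To prove it, put $u=Gg$ and $D=[g](\NN(u)+[g])$. By (\ref{energy}), $\eta\|u\|^2+\|wu\|^2\le CD$. The function $v=\chi u$ belongs to $H^2(\R^d)$ and solves
\be\label{veq}
(-\Delta-z)v=\chi g+f,\qquad f=[-\Delta,\chi]u+i\gamma w^2v .
\ee
Elliptic estimates on the shells $3<|y-x|<6$, $x\in\tilde X$, give
$$
\|w^{-1}f\|+\|u-v\|\le C(\|wu\|+\|g\|).
$$
The inequality $\|\varphi\nabla v\|\le C(\|\varphi v\|+\|\varphi\Delta v\|)$ holds for bounded weights with $|\nabla\varphi|\le\varphi$. Using it with $\varphi=1$, $w$ and $\langle y-x_0\rangle^{-1}$, we find
\be\label{force}
\int(\eta|v|+|g|+|f|)(|v|+|\nabla v|)\le CD .
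\ee
Let $a=(R^2+|y-x|^2)^{1/2}$. Integration by parts gives the Morawetz identity
$$
\Re\langle(-\Delta-E)v,\,2\nabla a\cdot\nabla v+v\Delta a\rangle
=2\int\nabla\bar v\cdot(\nabla^2a)\nabla v-\frac12\int|v|^2\Delta^2a .
$$
The left side is at most $CD$ by (\ref{force}). Also $\nabla^2a\ge R^2a^{-3}$ and $|\Delta^2a|\le Ca^{-3}$. Let $W=\sup_{x,\,R\ge R_0}R^{-1}\|v\|_{x,R}^2$, which is finite. For $R\ge R_0\ge1$ it follows that
$$
R^{-1}\|\nabla v\|^2_{x,2R}\le C(D+R_0^{-2}W).
$$
Testing (\ref{veq}) with $v$ times a cutoff at scale $R$ gives
$$
E\|v\|_{x,R}^2\le C\big(\|\nabla v\|_{x,2R}^2+R^{-2}\|v\|^2_{x,2R}+D\big).
$$
Thus $W\le C(D+R_0^{-2}W)$, and a large fixed $R_0$ yields $W\le CD$. So $\NN(u)^2\le CD$, which is (\ref{mor}).

Next we show that such waves are small on most of the region where they live. This is where $d\ge2$ is needed. Put $|u|_x=\|e^{-|y-x|}u\|$. We claim that
\be\label{nofocus}
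\eta\int|Gg|_x^4\,dx\le C\eta^{1/8}[g]^4 .
\ee
Let $q=2(d+1)/(d-1)\in\,]2,6]$. By the Tomas-Stein theorem \cite{To}, the Fourier transform maps $L^2$ densities on a sphere boundedly to $L^q(\R^d)$. Apply it in polar coordinates near $p^2=E$, with the Schwarz inequality in the radial variable, and use the Sobolev inequality for the remaining momenta. This gives
$$
\|\varphi\|_q^2\le C\big(R\|(-\Delta-E)\varphi\|^2+R^{-1}\|\varphi\|^2\big),\qquad R\ge1 .
$$
Let $[g]=1$ and $R=\eta^{-1/4}$. Take a partition of unity $\{\varphi_j\}$ at scale $R$, and let $Q_j$ be enlarged supports with bounded overlap. By (\ref{veq}) and the elliptic estimate for $\nabla v$,
$$
\|\varphi_jv\|_q^2\le CR^{-1}\|v\|^2_{L^2(Q_j)}+CR\|\chi g+f\|^2_{L^2(Q_j)} .
$$
By (\ref{mor}), the first terms are uniformly bounded and their sum is $O(1/R\eta)$. The sum of the second terms is $O(R)$. Hence
$$
\eta\|v\|_q^q\le C(R^{-1}+\eta R^3)\le C\eta^{1/4}.
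$$
Now $\int|v|_x^qdx\le C\|v\|_q^q$, $\int|u-v|_x^2dx\le C$ and $|u|_x\le C$. Therefore $\eta\int|u|_x^6dx\le C\eta^{1/4}$. Since also $\eta\int|u|_x^2dx\le C$, the Schwarz inequality gives (\ref{nofocus}).

Both (\ref{mor}) and (\ref{nofocus}) hold for $G^*$ as well, with the same proofs.

\section{Insertion of one scatterer}

We use two facts about the Poisson process \cite[Theorems 4.1 and 18.7]{LP}, the Mecke formula and the Poincar\'e inequality:
\begin{align}
\EE\sum_{x\in X}\Psi(X,x)&=\rho\int\EE\,\Psi(X\cup\{x\},x)\,dx,\label{mecke}\\
\Var\Psi(X)&\le\rho\int\EE|\Psi(X\cup\{x\})-\Psi(X)|^2dx .\label{poinc}
\end{align}
In this section $z=E+\rho\zeta$, with fixed $E>0$ and $\Im\zeta>0$.

A prime will mark the objects belonging to $X\cup\{x\}$. The isolated points of the two configurations differ by a set $Y$ contained in $|y-x|\le20$. Either $Y=\{x\}$, or $Y$ consists of the points which cease to be isolated. Multiplication by $\chi_Y$ maps the domains of $K$ and $K'$ into each other. With
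$$
V'_\pm=[-\Delta,\chi_Y]\mp i\gamma(w'^2-w^2)\chi_Y
$$
we obtain the resolvent identities
\begin{align}
G'g&=\chi_YGg+G'\big((1-\chi_Y)g-V_+'Gg\big),\label{r1}\\
G'g&=(1-\chi_Y)G'g+G(\chi_Y+V_-'G')g .\label{r2}
\end{align}
They also hold for $G^*$ and $G'^*$, with $V'_+$ and $V'_-$ interchanged.

Put $n_x(g)=|Gg|_x+|G^*g|_x+|g|_x$. Because $0\le w'^2-w^2\le e^{-2|y-x|}$, the last source in (\ref{r1}), multiplied by $e^{|y-x|}$, has norm at most $Cn_x(g)$. So (\ref{mor}) gives $|G'g|_x+|G'^*g|_x\le Cn_x(g)$, and then
$$
\rho^{1/2}\|(G'-G)g\|\le Cn_x(g),\qquad|\langle\varphi,(G'-G)g\rangle|\le Cn_x(\varphi)n_x(g).
$$
Consequently, the insertion changes $\rho\langle G\varphi,BGg\rangle$ by at most
$$
C\big(n_x(\varphi)n_x(\rho BGg)+n_x(g)n_x(\rho B^*G\varphi)+n_x(\varphi)n_x(g)\big).
$$
Here $[\rho BGg]\le C[g]$, and $\rho\int n_x(g)^4dx\le C\rho^{1/8}[g]^4$ by (\ref{nofocus}). From (\ref{poinc}) we conclude that
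\be\label{conc}
\Var\langle\varphi,Gg\rangle+\Var\langle\varphi,\rho G^*BGg\rangle\le C\rho^{1/8}[\varphi]^2[g]^2 .
\ee
The bounds used are deterministic, so (\ref{conc}) is also true for $G'$ with $x$ fixed.

Now let $\rho\to0$. With probability tending to 1, a given bounded set is far from $X$. On that event the functions $G'g$ and $\rho G^*BGg$, with $g\in L_+$, are bounded in $H^2$ on compact subsets of $\{|y-x|>1\}$. Together with Rellich's theorem, (\ref{conc}) therefore implies:

\smallskip
\noindent$(*)$\quad If the mean of one of these functions converges weakly in $L_-$, then the function converges to the same limit in probability, in $H^1_{\rm loc}(\{|y-x|>1\})$. The same is true of $G'^*g$.
\smallskip

Let $J=\chi_{\{0\}}$, $\omega=e^{-|y|}$ and $V_\pm=[-\Delta,J]\mp i\gamma\omega^2J$. By (\ref{mor}), along a subsequence $\EE G'$ with $x=0$ converges weakly to an operator $\tilde r:L_+\to L_-$. For other $x$ the limit is $\tilde r_x$. Suppose that random sources $s$ converge in probability in $L_+$ to a non-random $s_0$. Since $w'^2-w^2\to\omega_x^2$ locally, in probability, $(*)$ and (\ref{mor}) show that $(\chi_Y+V'_-G')s\to(J+V_-\tilde r)_xs_0$ in $L_+$. By (\ref{r2}),
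\be\label{cavity}
\rho^{1/2}\big\|G's-G(J+V_-\tilde r)_xs_0\big\|\to0\quad\text{in probability.}
\ee

This closes the equation for the mean resolvent $\EE G=\mathcal G(P)$. Let $\hat\psi\in C_0^\infty$. Then
\be\label{start}
\begin{gathered}
G(P^2-z)\psi=\chi\psi-GM\psi,\\
M=[-\Delta,\chi]-i\gamma w^2\chi-(1-\chi)(P^2-z).
\end{gathered}
\ee
We write $M\psi=\sum_{x\in X}s(X,x)$ by restricting it to the Voronoi cells of $X$. Pointwise,
$$
|s(X,x)|\le Ce^{-2|y-x|}(|\psi|+|\nabla\psi|+|\Delta\psi|),
$$
so $[s(X,x)]$ has a non-random bound which is integrable in $x$. For fixed $x$, the source $s(X\cup\{x\},x)$ converges in probability to $M^0_x\psi$, where $M^0=V_+-(1-J)(P^2-E)$. Define
\be\label{T}
T=(J+V_-\tilde r)M^0,\qquad\tilde\tau(p',p)=\langle e_{p'},Te_p\rangle,\qquad\tilde\tau(p)=\tilde\tau(p,p).
\ee
The function $\tilde\tau$ is smooth, and $\int T_x\psi\,dx=\tilde\tau(P)\psi$. We take the mean of (\ref{start}) and use (\ref{mecke}), (\ref{cavity}) and dominated convergence. The result is
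\be\label{dyson}
\big\|\big(\mathcal G(p)(p^2-z+\rho\tilde\tau(p))-1\big)\hat\psi\big\|=o(\rho^{1/2}).
\ee

It remains to identify $\tilde r$. The constant in (\ref{mor}) does not depend on $\zeta$. So $|\tilde\tau|\le C_\psi$ on the support of $\hat\psi$, independently of $\zeta$ and of the subsequence. Suppose first that $\Im\zeta>2C_\psi$, and let $\hat\varphi\in C_0^\infty$. On that support the function $(p^2-z+\rho\tilde\tau)^{-1}$ has $L^2$ norm $O(\rho^{-1/2})$. By (\ref{dyson}) it may replace $\mathcal G$ in $\langle\varphi,\mathcal G(P)\psi\rangle$, with an error $o(1)$. It may in turn be replaced by $(p^2-z)^{-1}$. Indeed, after the substitution $p^2=E+\rho\sigma$ the difference converges to an integral over the sphere containing the factor
$$
\int_\R\frac{d\sigma}{(\sigma-\zeta+\tilde\tau)(\sigma-\zeta)}=0 .
$$
Thus $\langle\varphi,\EE G\psi\rangle\to\langle\varphi,G_0\psi\rangle$. The left side is holomorphic and locally bounded in $\zeta$, so by Vitali's theorem the convergence holds for all $\Im\zeta>0$. By density it holds for all $\varphi,\psi\in L_+$.

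From now on $E$ belongs to a compact interval $I$ of regular energies. Put $h_\gamma=h-i\gamma\omega^2$. For small $\gamma$ a Neumann series defines $r=(h_\gamma-E-i0)^{-1}:L_+\to L_-$, continuous in $E$ and in $\gamma\ge0$. The identity $r(h_\gamma-E)\varphi=\varphi$ holds for compactly supported $\varphi$ in the domain of $h$, and for $\varphi=JG_0q$ with $q\in L_+$. In both cases it is the limit of a resolvent identity.

Let $u=\tilde rs$, $s\in L_+$. As a weak limit, $u$ lies locally in the domain of $h$ and satisfies $(h_\gamma-E)u=s$. The limit of (\ref{r2}) reads $Ju=G_0q$, with $q=Js+V_-u$. Hence $u=(1-J^2)u+JG_0q$, and so $u=rs$. We conclude that
\be\label{rr}
\tilde r=r .
\ee
In particular, no subsequence is needed in (\ref{cavity}) and (\ref{dyson}).

\section{Boltzmann equation}

Fix $\lambda>0$ and take $z=E+i\rho\lambda/2$. Let $B_\gamma(t)=e^{itK^*/\rho}Be^{-itK/\rho}$. By Plancherel's theorem,
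\be\label{lapl}
\int_0^\infty e^{-\lambda t}B_\gamma(t)\,dt=\frac1{2\pi}\int_\R\rho\,G^*BG\,dE .
\ee
Stationarity allows us to write
$$
\FF:=\rho\,\EE\,G^*BG=e^{i\rho\xi\cdot y}\Phi_E(P).
$$

We start with a bound on $\Phi_E$. The relation (\ref{energy}) implies $\eta\|Gs\|^2\le\|w^{-1}s\|^2/4\gamma$ for every real $E$. With $\varphi=(P^2-z)^{-1}\psi$ we have
$$
G\chi\psi=\chi\varphi-G([-\Delta,\chi]-i\gamma w^2\chi)\varphi .
$$
Therefore
$$
\rho\,\EE\|G\chi\psi\|^2\le C\rho\|\varphi\|_{H^1}^2,\qquad\rho\,\EE\|G(1-\chi)\psi\|^2\le C\rho\|\psi\|^2 .
$$
By Plancherel's theorem, the second bound remains true after its left side is integrated over $E\in\R$. The Schwarz inequality now gives
\be\label{Phib}
|\Phi_E(p)|\le C\rho\,(1+|p^2-z|^{-2}),\qquad E\in I.
\ee
It also shows that, if $\hat\psi$ is supported in a fixed compact subset of $\{p^2\in{\rm int}\,I\}$, then
\be\label{tail}
\int_{\R\setminus I}\EE|\langle\varphi,\rho G^*BG\psi\rangle|\,dE\le C\rho^{1/2}\|\varphi\|\|\psi\|\qquad\text{for all }\varphi\in L^2 .
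\ee

Fix $E\in I$. By (\ref{Phib}), along a subsequence the measures $\Phi_E(p)dp$ converge to a finite measure $\Phi_\infty$ on the sphere $p^2=E$. Correspondingly $\FF q\to\FF_\infty q:=\Phi_\infty(P)q$ weakly in $L_-$, for exponentially decaying $q\in L^2$.

We apply $\rho G^*B$ to (\ref{start}) and use (\ref{mecke}). The vector to be evaluated is
$$
u'=\rho G'^*BG's(X\cup\{x\},x),\qquad\|u'\|\le C\rho^{-1/2}[s(X\cup\{x\},x)].
$$
Let $\simeq$ denote equality up to $o(\rho^{-1/2})$ in $L^2$, in probability. Put
$$
q=T_x\psi,\qquad g=\rho BGq,\qquad u=G^*g .
$$
Since $\rho\|G'^*\|\le2/\lambda$, (\ref{cavity}) gives $u'\simeq G'^*g$. By the adjoint version of (\ref{r1}),
$$
G'^*g=\chi_Yu+G'^*\big((1-\chi_Y)g-V_-'u\big).
$$
Here $\|g\|=O(\rho^{1/2})$, and so $\NN(u)\le C$ and $\chi_Yu\simeq u$. By $(*)$ the last source converges in probability to the non-random vector $-(V_-)_x\FF_\infty q$. The adjoint version of (\ref{cavity}) now yields
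$$
u'\simeq\rho G^*BG\,T_x\psi-G^*T^\dagger_x\FF_\infty T_x\psi,\qquad T^\dagger=(J+V_+r^*)V_- .
$$
Integration over $x$ gives $\int T_x^\dagger\FF_\infty T_x\psi\,dx=m(P)\psi$, with the smooth function
$$
m(p)=(2\pi)^{-d}\int\langle e_p,T^\dagger e_{p'}\rangle\,\tilde\tau(p',p)\,\Phi_\infty(dp').
$$
By (\ref{mor}), $\rho\,\EE\|G^*B(1-\chi)\psi\|=o(\rho^{1/2})$. Inserting a factor $e^{i\rho\xi\cdot y}$ in front of $m(P)\psi$ costs $O(\rho)$. Thus we arrive at
\be\label{BS}
\Big\|\Big(\Phi_E(p)\big(p^2-z+\rho\tilde\tau(p)\big)-\rho\,\overline{\mathcal G(p+\rho\xi)}\,(\beta+m)(p)\Big)\hat\psi\Big\|=o(\rho^{1/2}).
\ee

Let us examine the coefficients on the sphere $p^2=p'^2=E$. There $M^0e_p=V_+e_p$. Since $V_\pm^*=-V_\pm$, we have
$$
(J+V_-r)V_+-(T^\dagger)^*=[-\Delta,J^2],
$$
and the matrix elements of the right side vanish on the sphere. Hence $\langle e_p,T^\dagger e_{p'}\rangle=\overline{\tilde\tau(p',p)}$ there. For $\gamma=0$ the scattering solution is $Je_p-rV_+e_p$, and it equals $e_p-G_0Te_p$ outside a ball. Therefore $\tilde\tau\to\tau$ on the sphere as $\gamma\to0$, uniformly in $E\in I$. Define
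$$
(\LL_\gamma f)(p)=(2\pi)^{1-d}\int\delta(p'^2-E)|\tilde\tau(p',p)|^2f(p')\,dp'+2\Im\tilde\tau(p)f(p).
$$
On continuous functions on the sphere, $\LL_\gamma$ tends in norm to the Markov generator $\LL$. We take $\gamma$ so small that, for all $E\in I$, $\Im\tilde\tau\le\lambda/4$ on the sphere and $\lambda-2i\xi\cdot p-\LL_\gamma$ is invertible.

Then $|p^2-z+\rho\tilde\tau(p)|\ge c|p^2-z|$ on bounded sets, for small $\rho$. Dividing in (\ref{dyson}) and (\ref{BS}) and using the Schwarz inequality, we get
\be\label{Phi}
\Phi_E(p)=\frac{\rho\,(\beta+m)}{(p^2-z+\rho\tilde\tau)\,(p^2+2\rho\,\xi\cdot p-\bar z+\rho\bar{\tilde\tau})}+o(1)\quad\text{in }L^1_{\rm loc}.
\ee
By dominated convergence, $\beta$, $m$, $\tilde\tau$ and $\xi\cdot p$ may be evaluated here at $\sqrt E\,p/|p|$. The radial integral is again a residue, and it gives
$$
\Phi_\infty=2\pi\delta(p^2-E)f(p)\,dp,\qquad f=\frac{\beta+m}{\lambda-2i\xi\cdot p-2\Im\tilde\tau}.
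$$
Substituting this into the definition of $m$, we find
$$
f=f_\gamma:=(\lambda-2i\xi\cdot p-\LL_\gamma)^{-1}\beta .
$$
So the limit does not depend on the subsequence, and the coefficients in (\ref{Phi}) are continuous in $E$. We may integrate (\ref{Phi}) over $E\in I$, thanks to (\ref{Phib}), and discard the other energies by (\ref{tail}). The same residue gives
\be\label{Elim}
\frac1{2\pi}\int_\R\Phi_E(p)\,dE\to f_\gamma(p)\quad\text{in measure on }\{p^2\in I\}.
\ee

Now we remove the absorption. As $\gamma\to0$, $f_\gamma$ tends to the Laplace transform of the solution $F$ of (\ref{boltz}). For a large ball and $\rho\le1$ we have $B=\Pi B\Pi$. Hence (\ref{compare}) implies
$$
\lim_{\gamma\to0}\limsup_{\rho\to0}\int_0^\infty e^{-\lambda t}\,\tn{\Pi(B(t)-B_\gamma(t))\Pi}\,dt=0 .
$$
The intervals $I$ cover almost all positive energies. So (\ref{tau}), (\ref{lapl}) and (\ref{Elim}) show that, for every $\lambda>0$,
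\be\label{Llim}
\int_0^\infty e^{-\lambda t}\big(F_\rho(t,\cdot)-F(t,\cdot)\big)dt\to0\quad\text{in }L^2_{\rm loc}.
\ee
Let $\hat\psi\in C_0^\infty$ be supported at regular energies. By (\ref{conc}) and (\ref{tail}), the diagonal element of (\ref{lapl}) in the state $\psi$ differs from its mean by $o(1)$ in probability. Using the last relation in (\ref{tau}) to remove the absorption, we see that the Laplace transform of $\langle\psi,B(t)\psi\rangle$ converges in mean square to that of $\int F|\hat\psi|^2$. Exponentials span a dense subspace of $L^1(\R_+)$, so in both statements $e^{-\lambda t}$ may be replaced by any integrable function.

To pass to a fixed time we need equicontinuity. Conjugation by $e^{-isH}$ preserves $\tn\cdot$, and so
$$
D_\rho(s):=\tn{B(t+s)-B(t)}^2=2(2\pi)^{-d}\Re\int\bar\beta\,(\beta-F_\rho(s,\cdot))\,dp
$$
does not depend on $t$. Clearly $D_\rho(s)\le2D_\rho(s')+2D_\rho(s+s')$. Averaging over $0\le s'\le1/\lambda$ gives
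$$
\sup_{0\le s\le1/\lambda}D_\rho(s)\le C\lambda\int_0^\infty e^{-\lambda s}D_\rho(s)\,ds
$$
with an absolute constant. By (\ref{Llim}) the right side has a limit as $\rho\to0$, and this limit vanishes as $\lambda\to\infty$. In view of (\ref{tau}), both $F_\rho(t,\cdot)$ and $\langle\psi,B(t)\psi\rangle$ are therefore close to their averages over a short time interval. This proves (a), and (c) for a dense set of $\psi$. Since $\|B(t)\|\le\|\beta\|_\infty$, the proof of Theorem 1 is complete.

\section{Scattering by long solenoids}

We return to (\ref{formal}), with a fixed boundary condition from the family of \cite{DS}, and fix $k>0$. From now on $\theta$ denotes the direction of the momentum. Let $S^\ell$ and $\LL^\ell$ be the scattering matrix and the collision operator of one solenoid with the potential $A_\ell$. Formula (\ref{coll}) can be written as
\be\label{diag}
(\LL^\ell\beta)(\theta)=4\pi\big(S^{\ell*}[\beta,S^\ell]\big)(\theta,\theta)
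=2\sum_{m,m'}\big(S^{\ell*}\beta S^\ell-\beta\big)_{mm'}e^{i(m-m')\theta}.
\ee

The scattering matrix $S$ of the infinitely long solenoid was found in \cite{DS}. Apart from a $2\times2$ block $\Sigma$ in the sectors $m=-1,0$, it is diagonal, with entries $e^{-i\pi\alpha}$ for $m\ge1$ and $e^{i\pi\alpha}$ for $m\le-2$. With $\phi=\theta'-\theta$, its kernel is
\be\label{kernel}
S(\theta',\theta)=\cos(\pi\alpha)\,\delta(\phi)+\frac{\sin\pi\alpha}{2\pi}\,{\rm p.v.}\frac{e^{-i\phi/2}}{\sin(\phi/2)}+\text{a smooth kernel}.
\ee
The cross-section is $\sigma(\theta',\theta)=(2\pi/k)|S(\theta',\theta)|^2$ for $\theta'\ne\theta$. It is not integrable in the forward direction, so the limit of (\ref{diag}) needs some care.

Put $a(r)=\alpha\kappa(r/\ell)$. In the sector $m$ the radial operator is
$$
h_m=-\partial_r^2-r^{-1}\partial_r+(m+a)^2r^{-2}.
$$
For fixed $m$ it differs from that of the infinitely long solenoid by a potential $O(r^{-2})$ supported in $r\ge\ell/2$. The integral of this potential is $O(1/\ell)$. Hence the Jost solutions converge, and $S^\ell_{mm'}\to S_{mm'}$.

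Next we need a bound which is uniform in $m$. Choose $m_0\ge2$, independent of $\ell$, so large that $U=((m+a)^2-1/4)r^{-2}$ satisfies $-U'\ge U/r$ and $U\ge m^2/2r^2$ for $m\ge m_0$. Let $u_m$ be the regular solution of $h_mu_m=k^2u_m$, normalized by
$$
u_m\sim(2/\pi kr)^{1/2}\cos(kr-m\pi/2-\pi/4+\delta_m),\qquad S_m^\ell=e^{2i\delta_m}.
$$
For $v=r^{1/2}u_m$, the function $v'^2+(k^2-U)v^2$ has the derivative $-U'v^2$, and it increases from 0 to $2k/\pi$. So $\int_0^\infty Uv^2dr/r\le2k/\pi$, and
\be\label{ode}
\int_0^\ell(v'^2+k^2v^2+Uv^2)\,dr\le C\ell,\qquad\int_0^\ell v^2dr\le C\ell^3/m^2 .
\ee
Let $Q_m=\partial_r-(m+a)/r$ and $b=a'/r$. Then $Q_m^*Q_m=h_m+b$ and $Q_mQ_m^*=h_{m+1}-b$, so that
$$
(h_{m+1}-k^2)Q_mu_m=(b'+2bQ_m)u_m .
$$
Multiply by $u_{m+1}r$ and integrate. On the left only the Wronskian at infinity remains, with modulus $(2k/\pi)|\sin(\delta_{m+1}-\delta_m)|$. On the right, $b$ is supported in $[\ell/2,\ell]$ and $|b|+|b'|\le C\ell^{-2}$. Let $\varepsilon_m\in\,]-\pi,\pi]$ be the argument of $S^\ell_{m+1}/S^\ell_m$. By (\ref{ode}),
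\be\label{eps}
|\varepsilon_m|\le C/\max(\ell,m),\qquad\sum_{m\ge m_0}\varepsilon_m^2\le C/\ell .
\ee

For fixed $\ell$, $S^\ell_m\to1$ faster than any power of $m$. So the sum $\sum_{m\ge m_0}\varepsilon_m$ converges, and it equals $-\arg S^\ell_{m_0}$ modulo $2\pi$. To fix the multiple of $2\pi$, replace $\alpha$ by $s\alpha$, $|s|\le1$. All the estimates are uniform in $s$, and the sum is continuous in $s$ and vanishes at $s=0$. Hence it tends to $\pi s\alpha$ as $\ell\to\infty$. The case $s=-1$ describes the negative sectors, and altogether
$$
\sum_{m\ge m_0}\varepsilon_m\to\pi\alpha,\qquad\sum_{m<-m_0}\varepsilon_m\to\pi\alpha .
$$

Now take $\beta=e^{in\theta}$ in (\ref{diag}). The finitely many terms with $|m'|\le m_0+|n|$ converge to the full expression (\ref{diag}) for $S$. By (\ref{eps}), the other terms give
$$
2e^{in\theta}\sum_{|m'|>m_0+|n|}\big(\overline{S^\ell_{m'+n}}S^\ell_{m'}-1\big)\to-4\pi\alpha\,in\,e^{in\theta}.
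$$
The expression for $S$ is evaluated with (\ref{kernel}). The kernel of $[\beta,S]$ is smooth and equals $\pi^{-1}\sin(\pi\alpha)\beta'(\theta)$ on the diagonal. So the $\delta$ function contributes $2\sin(2\pi\alpha)\beta'$. We conclude that $\LL^\ell\beta\to\LL^\infty\beta$ for all trigonometric polynomials, where
\be\label{final}
\begin{split}
(\LL^\infty\beta)(\theta)={}&2\big(\sin2\pi\alpha-2\pi\alpha\big)\beta'(\theta)\\
&+2k\ {\rm p.v.}\!\int\sigma(\theta',\theta)\big(\beta(\theta')-\beta(\theta)\big)\,d\theta'.
\end{split}
\ee

By unitarity the jump rates of $\LL^\ell$ have equal integrals over $\theta$ and over $\theta'$. Hence $\LL^\ell$ is dissipative in $L^2(S^1)$. By the second expression in (\ref{diag}), $\LL^\infty$ is a Fourier multiplier plus a bounded band matrix, so trigonometric polynomials form a core for it. The Trotter-Kato theorem now gives our second result.

\medskip\noindent{\bf Theorem 2.} {\it Let $0<\alpha<1$, and let the solenoids carry any fixed self-adjoint boundary condition. For every $k>0$, the solutions of {\rm(\ref{boltz})} with $\LL=\LL^\ell$ converge in $L^2(S^1)$, as $\ell\to\infty$, to the solution with $\LL=\LL^\infty$. Consequently, all statements of Theorem 1 hold for {\rm(\ref{formal})} in the limit $\lim_{\ell\to\infty}\lim_{\rho\to0}$, with the collision operator {\rm(\ref{final})}.}
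\medskip

The term $-4\pi\alpha\beta'$ in (\ref{final}) is the classical Lorentz force of the return flux. The term $2\sin(2\pi\alpha)\beta'$ is the transverse force of the solenoids themselves, and it is the same for all boundary conditions. Three cases are worth writing out.

\smallskip
\noindent(i) For the pure Aharonov-Bohm condition, the direction of motion is a Cauchy process with drift, wrapped on the circle and independent of the energy:
$$
\EE\,e^{in(\theta_t-\theta_0)}=\exp\big(2nt\,(e^{2\pi i\alpha}-1-2\pi i\alpha)\big),\qquad n\ge0 .
$$

\noindent(ii) If the boundary condition conserves angular momentum, then $\Sigma={\rm diag}(\Sigma_{11},\Sigma_{22})$. The mean velocity, viewed as a complex number, is proportional to $e^{\nu t}$, where
$$
\nu=2\big(e^{i\pi\alpha}\bar\Sigma_{11}+\bar\Sigma_{22}\Sigma_{11}+e^{i\pi\alpha}\Sigma_{22}-3\big)-4\pi i\alpha .
$$
Thus the barrier can be detected in the relaxation rate $-\Re\nu$ and in the Hall angle.

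\smallskip
\noindent(iii) If $\alpha=1/2$, the transverse force of the solenoids vanishes, and only the Lorentz force and the jumps remain.

\section{Conclusions}

We have derived the linear Boltzmann equation for the quantum Lorentz gas at low density, for all macroscopic times and in all dimensions $d\ge2$. The scatterer need not be small, regular or symmetric, and it enters the limit only through its scattering matrix. For a fixed initial wave packet the equation describes a typical sample and not just the average. For solenoids, the whole five-parameter family of \cite{DS} leads to the single transport law (\ref{final}).

Two restrictions should be kept in mind. First, the absorption is removed by an argument which averages over momenta. For the nearly monochromatic packets $\rho^{d/2}\varphi(\rho y)e^{ip_0\cdot y}$ of \cite{EE}, Theorem 1(a) therefore gives convergence in measure with respect to $p_0$, and not for each $p_0$.

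Second, the scatterers have compact support, and so the limit $\ell\to\infty$ is taken last. The opposite order, which corresponds to the magnetic impurities of \cite{DFO}, is not treated here. In that model the insertion of a solenoid changes phases at all distances, and the estimates of Section 4 do not apply. We expect the limit to be (\ref{final}) without the Lorentz term.

\end{document}
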